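\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\w}{\omega}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{crllr}[thrm]{Corollary}
\newtheorem{prpstn}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfntn}[thrm]{Definition}
\newtheorem{xmpl}[thrm]{Example}
\newtheorem{rmrk}[thrm]{Remark}

\begin{document}
\title{Motion of discrete interfaces in high-contrast random environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that minimizing movements of ferromagnetic energies on periodic and random lattices converge to the curvature flow of the homogenized surface tension. This holds in every dimension, for arbitrary contrast, for arbitrary compact initial sets and past singularities. Let $\e$ be the lattice spacing and $\tau$ the time step. In periodic environments the flows converge if and only if $\e\ll\tau$. In random environments with short-range dependence they converge almost surely when $\tau\geq\e^{\alpha}$ with $\alpha<\frac{d-1}{2d-1}$. On the random parking lattice the limit is motion by mean curvature. A power-law separation of the two scales cannot be avoided: for independent weights with bounded densities in the plane, all interfaces are pinned when $\tau\leq\e^{1-\beta}$, for some $\beta>0$.
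\end{abstract}
\maketitle

\section*{Introduction}
Almgren, Taylor and Wang \cite{ATW} and Luckhaus and Sturzenhecker \cite{LS} showed how to obtain a curvature flow from a surface energy by repeated minimization. For a time step $\tau$, the set $A^{k+1}$ is a minimizer of
\begin{equation}\label{atw}
A\mapsto\int_{\partial^*A}\varphi(\nu)\,d\HH^{d-1}+\frac1\tau\int_{A\Delta A^k}\dist(x,\partial A^k)\,dx .
\end{equation}
Let $\varphi$ be any norm, and let the distance come from a norm with dual norm $\psi$. Chambolle, Morini, Novaga and Ponsiglione \cite{CMNP} proved that the scheme converges to a unique level set flow with normal velocity
\begin{equation}\label{flow}
V=-\psi(\nu)\,\kappa_\varphi ,
\end{equation}
where $\kappa_\varphi$ is the anisotropic, possibly crystalline, mean curvature.

In a ferromagnet the surface energy is itself a limit. It arises by homogenization from a weighted perimeter $P_\e$ on a periodic or random lattice of spacing $\e$ \cite{ACR,BP}. One would like to know whether the scheme for $P_\e$ also leads to \eqref{flow}. A diagonal argument gives this when $\e$ is small enough in terms of $\tau$, but does not say how small (see \cite[Chapter 8]{B}). Some condition is needed, since $P_\e$ has many local minimizers. In continuous time, heterogeneities can stop the motion altogether \cite{FM}.

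Braides, Gelli and Novaga \cite{BGN} found that the critical scaling is $\tau\sim\e$ for equal weights on $\Z^2$. Special periodic weights on $\Z^2$ and sets with sides parallel to the axes were treated in \cite{BS,S}. Chambolle, De Gennaro and Morini \cite{CDM} proved convergence for all sets in all dimensions, for a modified scheme with translation invariant interactions, where no homogenization takes place. Ruf \cite{R} began the study of random environments, with rectangles on $\Z^2$ and weights $1+O(\e)$. He left high contrast open, and predicted a motion by mean curvature on isotropic stochastic lattices when $\e\ll\tau$. The recent work \cite{FI} concerns the different problem of interfaces driven through random obstacles by a force.

In this paper we treat arbitrary compact sets in any dimension $d\geq2$, on general lattices with weights of arbitrary contrast.
\begin{itemize}
\item In every periodic environment the discrete flows converge to \eqref{flow} if and only if $\e\ll\tau$ (Theorem \ref{periodic}).
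\item In random environments with short-range dependence they converge almost surely if $\tau\geq\e^\alpha$ with $\alpha<\frac{d-1}{2d-1}$ (Theorem \ref{main}). On the random parking lattice the limit is mean curvature flow (Corollary \ref{mcf}). For a class of independent weights on $\Z^d$, any $\alpha<1-\frac2d$ is allowed (Theorem \ref{highd}).
\item In random environments $\e\ll\tau$ is not sufficient. For independent weights with bounded densities on a planar lattice, isotropic or not, nothing moves in the limit if $\tau\leq\e^{1-\beta}$ (Theorem \ref{pinning}).
\end{itemize}
We do not identify the critical exponent in the random case.

Since no regularity of the homogenized $\varphi$ is available in this generality, we never compute the velocity of a single step. In Section \ref{sec:limit} we show that $\Gamma$-convergence, with no rate, identifies the limit as soon as one step of the scheme commutes with translations up to an error $o(\tau)$. The idea that translation invariance yields an inequality for the distance function comes from \cite{CMP,CMNP}. Here we use it to prove an avoidance principle between flows of two different energies. In Section \ref{sec:env} we estimate the error by comparing the environment with its own translates. The pinning proof in Section \ref{sec:pin} adapts the method of attractive geodesics of Dembin, Elboim and Peled \cite{DEP}, and shows that an interface can advance only by large jumps.

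\section{Notation and preliminaries}
\subsection{The random model}
Fix $d\geq2$, $M\geq1$ and a norm $\|\cdot\|$ on $\R^d$ with dual norm $\psi$. Distances, Lipschitz constants and the closed balls $B_r(x)$, $B_r=B_r(0)$, refer to $\|\cdot\|$. The signed distance is $d_F=\dist(\cdot,F)-\dist(\cdot,F^c)$, and $|F|$ is the Lebesgue measure. Constants $C,c>0$ depend on $d$, $M$ and the norm, and may change from line to line.

\begin{dfntn}\label{env}
A \emph{lattice} is a set $\LL\subset\R^d$ of \emph{sites} at mutual distance at least $1/M$, such that $\dist(\cdot,\LL)\leq M$. Two sites form a \emph{bond}, written $i\sim j$, if their closed Euclidean Voronoi cells share a $(d-1)$-dimensional face. An \emph{environment} is a lattice with weights $c_{ij}=c_{ji}\in[1/M,M]$ on its bonds.

A random environment is \emph{stationary and ergodic} if an ergodic measure preserving action of $\Z^d$ on the probability space translates it. It has \emph{short-range dependence} if in addition the action is the shift of an i.i.d.\ family $\w=(\w_z)_{z\in\Z^d}$, and the following holds. For $\varrho\geq1$, the sites in $[0,1)^d$ with their cells, bonds and weights coincide with a function of $(\w_z)_{\|z\|\leq\varrho}$, outside an event whose probability is $O(\varrho^{-p})$ for every $p$.
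\end{dfntn}

\begin{xmpl}
A periodic environment, rescaled to have period one, is stationary and ergodic. I.i.d.\ weights on $\Z^d$ have short-range dependence. So does the random parking lattice with $c_{ij}=1$, by the exponential stabilization proved in \cite{SPY}. Its law is invariant under rotations \cite{GP}.
\end{xmpl}

Let $R_0$ bound the lengths of bonds and the diameters of cells. Let $\A_\e$ be the class of unions of cells of $\e\LL$. We identify such a union with its set of sites and perform Boolean operations on sites. Put
\[
P_\e(A)=\e^{d-1}\sum_{i\sim j,\ \e i\in A,\ \e j\notin A}c_{ij}.
\]
Then $P_\e(A)=P_\e(A^c)\geq c\,\HH^{d-1}(\partial A)$, and
\begin{equation}\label{submod}
P_\e(A\cup A')+P_\e(A\cap A')\leq P_\e(A)+P_\e(A').
\end{equation}
Starting from a bounded $A^0\in\A_\e$, let $A^{k+1}$ be any bounded minimizer in $\A_\e$ of
\[
A\mapsto P_\e(A)+\frac1\tau\int_{A\Delta A^k}\mathsf d_\e(x,\partial A^k)\,dx .
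\]
The empty set stays empty. Here $\mathsf d_\e$ is any measurable function with $\dist\leq\mathsf d_\e\leq\dist+M\e$. This includes the exact distance and the discrete $\ell^\infty$-distance of \cite{BGN,R}. The \emph{discrete flow} is $A(t)=A^{\lfloor t/\tau\rfloor}$. Comparing $A^{k+1}$ with $A^k$ gives
\begin{equation}\label{diss}
\sum_{k\geq0}\int_{A^{k+1}\Delta A^k}\dist(x,\partial A^k)\,dx\leq\tau P_\e(A^0).
\end{equation}
Dividing all lengths by $\e$ replaces $(\e,\tau)$ by $(1,T)$, where
\[
T=\tau/\e^2 .
\]
We then speak of \emph{lattice units} and write $P=P_1$.

We will use the following standard form of Talagrand's convex distance inequality \cite{T}. Let $Y$ be a function on a product probability space and let $\PP(\mathcal G)\geq3/4$. Suppose that each $\w\in\mathcal G$ has a set $Z(\w)$ of at most $n$ coordinates such that $Y(\w')\leq Y(\w)+b\,\#\{z\in Z(\w):\w'_z\neq\w_z\}$ for all $\w'\in\mathcal G$. Then
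\begin{equation}\label{tal}
\PP\big(\mathcal G\cap\{|Y-\operatorname{Med}Y|\geq t\}\big)\leq8\exp\big(-t^2/(4b^2n)\big).
\end{equation}

\subsection{The static limit}
For a norm $\varphi$ put $P_0(A)=\int_{\partial^*A}\varphi(\nu)\,d\HH^{d-1}$, and let $\A_0$ be the class of sets of finite perimeter. Results of the following type are known \cite{ACR,BP}. To cover our class of environments we include a proof by convex duality, in the spirit of \cite{CT}.

\begin{prpstn}\label{gamma}
For a stationary and ergodic environment there is a deterministic norm $\varphi$ such that almost surely the following holds as $\e\to0$. All sets are bounded or have bounded complement.
\begin{enumerate}
\item[(i)] If $A_\e\in\A_\e$, $A\in\A_0$ and $|A_\e\Delta A|\to0$, then $\liminf P_\e(A_\e)\geq P_0(A)$.
\item[(ii)] If $A\in\A_0$ and $\dist(K,A^c)>0$, there are $A_\e\in\A_\e$ with $A_\e\supset K$, $|A_\e\Delta A|\to0$ and $P_\e(A_\e)\to P_0(A)$.
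\end{enumerate}
\end{prpstn}

\begin{proof}
For a bounded stationary field $F$ on oriented bonds put $\langle F\rangle=\frac12\EE\sum_{i\in[0,1)^d}\sum_{j\sim i}F_{ij}$. By the ergodic theorem, $\frac12\e^d\sum_{i,j}F_{ij}\delta_{\e i}$ converges vaguely to $\langle F\rangle\,dx$ almost surely. We use this for countably many fields. Define the seminorm
\[
\varphi(p)=\inf\big\{\langle c_{ij}|p\cdot(j-i)+w_j-w_i|\rangle:\ w\text{ bounded and stationary}\big\}.
\]

(i) Fix a rational $p$. The Hahn--Banach theorem gives a stationary antisymmetric field $z$ with $|z_{ij}|\leq c_{ij}$ which annihilates gradients, that is $\sum_jz_{ij}=0$, and such that $\xi=\langle z_{ij}(j-i)\rangle$ satisfies $\xi\cdot p=\varphi(p)$. Let $0\leq\zeta\in C_c^\infty$, $\zeta_i=\zeta(\e i)$ and $\chi_i=1_{A_\e}(\e i)$. Summation by parts yields
\[
\frac{\e^{d-1}}4\sum_{i,j}z_{ij}(\zeta_i+\zeta_j)(\chi_i-\chi_j)=\frac{\e^{d-1}}4\sum_{i,j}z_{ij}(\chi_i+\chi_j)(\zeta_j-\zeta_i)\to\int_{\partial^*A}\zeta\,\xi\cdot\nu\,d\HH^{d-1}.
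\]
Sum over finitely many pairs $(p,\zeta)$ with $\sum\zeta\leq1$. The left sides add up to at most $P_\e(A_\e)$, and the supremum of the sums on the right is $P_0(A)$.

(ii) By passing to complements, we first construct $A_\e$ for bounded $A$, ignoring $K$. Let $g$ be a mollification of $1_A$, so that $\int\varphi(\nabla g)\leq P_0(A)$, and let $\eta>0$. Take a fine smooth partition of unity $(\zeta_a)$. Let $w^a$ be almost optimal for a rational vector close to $\nabla g$ on the support of $\zeta_a$, with $w^a=0$ if $g$ vanishes there. Then $g_i=g(\e i)+\e\sum_a\zeta_a(\e i)w_i^a$ satisfies
\[
\limsup\tfrac12\e^{d-1}\textstyle\sum_{i,j}c_{ij}|g_i-g_j|\leq P_0(A)+\eta .
\]
Choose a superlevel set with level in $(\eta,1-\eta)$ by the coarea formula, and take a diagonal sequence.

To obtain $A_\e\supset K$, fix $0<2b\leq\dist(K,A^c)$ and add to $A_\e$ the sites within distance $t\in(b/2,b)$ of $K$. A bond is newly cut only if one of its cells lies in $A\setminus A_\e$, and only for $t$ in an interval of length $C\e$. So for some $t$ the added energy is at most $C|A\setminus A_\e|/b\to0$.

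Finally, (ii) implies $P_0(A)\geq c\,\HH^{d-1}(\partial^*A)$ for all $A$. Testing with thin slabs shows that $\varphi$ is a norm.
\end{proof}

\subsection{Results for the continuum model}
We take the following facts from \cite{CMNP}. They hold for arbitrary norms $\varphi$ and $\psi$.

\begin{thrm}[Chambolle, Morini, Novaga, Ponsiglione]\label{cmnp}
\leavevmode
\begin{enumerate}
\item[(i)] For compact $E\neq\emptyset$ there is a $1$-Lipschitz function $w$ such that, for each $r$, the sets $\{w<r\}$ and $\{w\leq r\}$ are the smallest and the largest minimizer of $S\mapsto P_0(S)+\frac1\tau\int_S(d_E-r)$. One step of the scheme \eqref{atw} is $E\mapsto\{w\leq0\}$.
\item[(ii)] Let $A\neq\emptyset$ be compact and let $\bar E^k_\lambda$ be the iterates of $\{d_A\leq\lambda\}$. Let $u\in C(\R^d\times[0,\infty))$ be the level set solution of \eqref{flow} with $u(\cdot,0)=d_A$. If $\lambda'<\lambda<\lambda''$, then in each compact subset of space-time, for small $\tau$,
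\[
\{u(\cdot,t)\leq\lambda'\}\subset\bar E_\lambda^{\lfloor t/\tau\rfloor}\subset\{u(\cdot,t)\leq\lambda''\}.
\]
\end{enumerate}
For smooth $\varphi$ and $\psi$, the function $u$ is the usual viscosity solution.
\end{thrm}

\begin{dfntn}
Let $\e_n,\tau_n\to0$. Discrete flows $A_n(t)$ with these parameters \emph{start near} a compact set $A\neq\emptyset$ if, for each $\lambda>0$, eventually $\{d_A\leq-\lambda\}\subset A_n(0)\subset\{d_A\leq\lambda\}$. They \emph{converge to the flow \eqref{flow}} if for all $\lambda,t_0>0$ and all large $n$,
\begin{equation}\label{conv}
\{u(\cdot,t)\leq-\lambda\}\subset A_n(t)\subset\{u(\cdot,t)\leq\lambda\}\qquad\text{for }0\leq t\leq t_0 .
\end{equation}
The scheme \emph{homogenizes} along $(\e_n,\tau_n)$ if this holds for every $A$ and all discrete flows starting near $A$.
\end{dfntn}

If $|\{u(\cdot,t)=0\}|=0$, then \eqref{conv} gives $A_n(t)\to\{u(\cdot,t)<0\}$ in $L^1$.

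\begin{rmrk}\label{necessary}
Each cell contains a ball of radius $c\e$. Hence \eqref{diss} implies
\[
|A(t)\Delta A^0|\leq C(\tau/\e)P_\e(A^0).
\]
If $\tau_n/\e_n$ is bounded along a subsequence, a large ball never loses half of its volume, whereas under \eqref{flow} it vanishes in finite time. So $\e_n=o(\tau_n)$ is necessary for homogenization in every environment.
\end{rmrk}

\section{Homogenized limit motion of a compact set}\label{sec:limit}
This section is deterministic.

\subsection{Qualitative behavior}
Let $f$ be measurable with $|f-f_0|\leq\sqrt\tau$, where $f_0$ is $1$-Lipschitz. If $f_0\to+\infty$ at infinity, an \emph{$f$-minimizer} is a bounded set minimizing $P_\e(S)+\frac1\tau\int_Sf$ in $\A_\e$. If $f_0\to-\infty$, it is the complement of a $(-f)$-minimizer. We allow $\e=0$, and then inclusions of minimizers hold up to null sets. The iterate $A^{k+1}$ is an $f$-minimizer for some $f$ with $|f-d_{A^k}|\leq M\e$. Testing with union and intersection in \eqref{submod} shows that
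\begin{equation}\label{comp}
\text{if }f>g,\text{ every $f$-minimizer is contained in every $g$-minimizer.}
\end{equation}
The next lemma is the lattice version of the density estimates of \cite{ATW,LS}.

\begin{lmm}\label{density}
Let $0<\e\leq c\sqrt\tau$ and let $S$ be an $f$-minimizer in any environment.
\begin{enumerate}
\item[(a)] $\{f_0\leq-C\sqrt\tau\}\subset S\subset\{f_0\leq C\sqrt\tau\}$. This also holds for $\e=0$.
\item[(b)] If $x\in S$ and $C\e\leq r\leq\sqrt\tau$, then $S\cap B_r(x)$ contains a ball of radius $cr$. The same holds for $S^c$.
\item[(c)] If $\e\leq b\leq r\leq\sqrt\tau$, then $|B_r(x)\cap(\partial S+B_b)|\leq Cbr^{d-1}$ for all $x$.
\end{enumerate}
\end{lmm}

\begin{proof}
We use lattice units. For a site $x\in S$ let $S_r$ consist of the cells of $S$ with site in $B_r(x)$, and put $V(r)=|S_r|$. Comparison with $S\setminus S_r$ and the isoperimetric inequality give
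\begin{equation}\label{ode}
cV(r)^{1-1/d}\leq P(S_r)\leq C\big(V(r+R_0)-V(r)\big)-\frac1T\int_{S_r}f .
\end{equation}
Suppose $f_0(x)=K\sqrt T$ with $K\geq3$. Then $f\geq(K-3)\sqrt T$ on $S_{\sqrt T}$, and iterating \eqref{ode} gives $V(\sqrt T)\geq cT^{d/2}$. Since $V(r+R_0)-V(r)\leq Cr^{d-1}$ for $r\geq1$, inequality \eqref{ode} at $r=\sqrt T$ yields $K\leq C$. The same argument for $S^c$ completes (a). For $\e=0$ take a density point $x$ and replace the difference by $V'(r)$.

By (a), $|f|\leq C\sqrt T$ within distance $3\sqrt T$ of $\partial S$. Let $\dist(x,\partial S)\leq\sqrt T$. For $r\leq c\sqrt T$ the integral in \eqref{ode} can be absorbed on the left. We obtain $V(r)\geq cr^d$ and $P(S_r)\leq Cr^{d-1}$ for $1\leq r\leq\sqrt T$, and likewise for $S^c$. By the relative isoperimetric inequality, $\HH^{d-1}(\partial S\cap B_r(x))$ is comparable to $r^{d-1}$ for $x\in\partial S$ and $C\leq r\leq\sqrt T$. A covering argument gives (c). The volume bound and (c), with $b$ a small multiple of $r$, give (b).
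\end{proof}

\subsection{An avoidance principle}
For the rest of this section fix an environment satisfying (i) and (ii) of Proposition \ref{gamma}. Let $\tau_n\to0$ and $\e_n=o(\tau_n)$, where the $\e_n$ are all positive or all zero. In the second case (i) and (ii) hold as well, by lower semicontinuity. We often omit the index $n$.

\begin{dfntn}
Sets $E^k=E_n^k\subset\R^d$, all bounded or all with bounded complement, form a \emph{superflow} if for each $t_0$ there are $0\leq\delta_n=o(\tau_n)$ with the following property. For large $n$, $k\tau\leq t_0$ and $\delta<r\leq1$, every $(d_{E^k}-r)$-minimizer $S$ satisfies
\begin{equation}\label{super}
d_{E^{k+1}}\geq r-\delta\quad\text{a.e.\ outside }S .
\end{equation}
If $E^k$ is $\emptyset$ or $\R^d$, we take $S=E^k$.
\end{dfntn}

By Theorem \ref{cmnp}(i), both $\bar E_\lambda^k$ and $(\bar E_\lambda^k)^c$ are superflows with $\e=\delta=0$. The following inequality turns many steps of a superflow into one static comparison.

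\begin{lmm}\label{sweep}
Let $E^k$ be a superflow and $a\in\R$. For $k_0\leq k\leq k_1\leq t_0/\tau$ let $S_k$ be a $(d_{E^k}-r_k)$-minimizer, where $r_k\in(\delta,1]$ and $r_k-r_{k-1}\leq a\tau$. Put $G=\bigcup_kS_k$. Then every $H\in\A_\e$ with bounded boundary and $H\supset S_{k_0}$ satisfies
\[
P_\e(H\cup G)\leq P_\e(H)+(a+\delta/\tau)\,|G\setminus H| .
\]
\end{lmm}

\begin{proof}
Put $H_k=H\cup S_{k_0}\cup\dots\cup S_k$. By \eqref{submod} and minimality,
\[
P_\e(H_k)-P_\e(H_{k-1})\leq P_\e(S_k)-P_\e(S_k\cap H_{k-1})\leq\frac1\tau\int_{S_k\setminus H_{k-1}}(r_k-d_{E^k}).
\]
The domain of integration lies outside $S_{k-1}$. By \eqref{super}, the integrand is at most $r_k-r_{k-1}+\delta$. Sum over $k$.
\end{proof}

\begin{lmm}\label{speed}
Let $E^k$ be a superflow and $0<R\leq1$. For large $n$ we have $E^l\subset E^k+B_R$ whenever $k\leq l\leq t_0/\tau$ and $(l-k)\tau\leq cR^2$.
\end{lmm}

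\begin{proof}
Let $K$ be a large constant and $(l-k)\tau\leq R^2/(4K)$. Suppose $x\in E^l$ and $\dist(x,E^k)\geq R$. Apply Lemma \ref{sweep} with
\[
r_j=R/2-K(j-k)\tau/R\geq R/4,\qquad k\leq j\leq l .
\]
Let $H^c$ consist of the cells with site in $B_{R/8}(x)$, or be this ball if $\e=0$. By Lemma \ref{density}(a), $S_k\subset H$ and $H^c\subset S_l$. Hence $0\leq CR^{d-1}-c\,(K/R-o(1))R^d$, which is false for large $K$.
\end{proof}

\begin{prpstn}\label{avoid}
Let $E^k$ and $F^k$ be superflows with the same $\tau_n$ and possibly different $\e_n$. Assume that $E^k$ and $(F^k)^c$ are uniformly bounded on bounded time intervals, and that $\liminf_n\dist(E^0,F^0)>0$. Then for each $t_0$ and large $n$, $E^k\cap F^k=\emptyset$ for all $k\leq t_0/\tau$.
\end{prpstn}

\begin{proof}
Consider the lower semicontinuous function
\[
\Delta(t,s)=\liminf_{n\to\infty,\ k\tau_n\to t,\ l\tau_n\to s}\min\{1,\dist(E_n^k,F_n^l)\}.
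\]
By Lemma \ref{speed}, $\Delta_0=\Delta(0,0)>0$ and
\begin{equation}\label{holder}
\Delta(t',s')\geq\Delta(t,s)-C\sqrt{t'-t}-C\sqrt{s'-s}\qquad\text{for }t'\geq t,\ s'\geq s .
\end{equation}
It suffices to prove $\Delta(t,t)\geq\Delta_0$ for all $t$. Suppose this fails.

\textbf{Step 1} Doubling the time variable.
By \eqref{holder} and lower semicontinuity, there is $t_1>0$ such that $\Delta_1=\Delta(t_1,t_1)\in(0,\Delta_0)$ and $\Delta(t,t)\geq\Delta_1$ on $[0,t_1]$. Choose $\gamma>0$ with $\Delta_1+\gamma t_1<\Delta_0$. Let $(\bar t,\bar s)$ minimize $\Delta(t,s)+\gamma t+(t-s)^2/\mu$ on $[0,t_1]^2$. The minimum is at most $\Delta_1+\gamma t_1$, so $|\bar t-\bar s|\leq\sqrt\mu$. Fix $\mu$ so small that \eqref{holder} gives $\bar t,\bar s>0$ and $2\rho:=\Delta(\bar t,\bar s)\in(0,1)$. With $p=2(\bar t-\bar s)/\mu$ put
\[
r_1(t)=\rho-(\gamma+p)(t-\bar t)-\tfrac3\mu(t-\bar t)^2,\qquad r_2(s)=\rho+p(s-\bar s)-\tfrac3\mu(s-\bar s)^2 .
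\]
Minimality gives, on $[0,t_1]^2$,
\begin{equation}\label{touch}
\Delta(t,s)\geq r_1(t)+r_2(s)+\big((t-\bar t)^2+(s-\bar s)^2\big)/\mu .
\end{equation}
Take $\sigma>0$ small and $\lambda_0=\sigma^2/(4\mu)$. On $[\bar t-\sigma,\bar t]$ and $[\bar s-\sigma,\bar s]$, respectively, we then have $\rho/2<r_i<1-\lambda_0$ and $r_i'<a_i$, where $a_1+a_2<0$.

\textbf{Step 2} Two overlapping sets.
Along a subsequence choose $k_1\tau\to\bar t$ and $l_1\tau\to\bar s$ with $\dist(E^{k_1},F^{l_1})\to2\rho$. Choose also $k_0\tau\to\bar t-\sigma$ and $l_0\tau\to\bar s-\sigma$. Along a further subsequence the $1$-Lipschitz functions
\[
1\wedge\min_{k_0\leq k\leq k_1}\big(\dist(\cdot,E^k)-r_1(k\tau)\big),\qquad1\wedge\min_{l_0\leq l\leq l_1}\big(\dist(\cdot,F^l)-r_2(l\tau)\big)
\]
converge locally uniformly to functions $g_1$ and $g_2$. Choose first $\lambda_1$ and then $\lambda_2$ in $(0,\lambda_0)$ so that the sets $G_i=\{g_i\leq\lambda_i\}$ have finite perimeter, $|\{g_i=\lambda_i\}|=0$, and $\HH^{d-1}(\partial^*G_1\cap\partial^*G_2)=0$. Almost all levels have these properties. The last one implies
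\begin{equation}\label{equal}
P_0(G_1\setminus G_2)+P_0(G_2\setminus G_1)=P_0(G_1)+P_0(G_2).
\end{equation}
Midpoints of almost closest pairs in $E^{k_1}\times F^{l_1}$ accumulate at a point where $g_1,g_2\leq0$. Hence $|G_1\cap G_2|>0$.

\textbf{Step 3} Passage to the limit.
For $k_0\leq k\leq k_1$ let $S_k$ be a $(d_{E^k}-r_1(k\tau)-\lambda_1)$-minimizer. By Lemma \ref{density}(a), $\bigcup_kS_k\to G_1$ in $L^1$. If $x\in S_{k_0}$, the same lemma and \eqref{touch} give, uniformly in $l_0\leq l\leq l_1$,
\[
\dist(x,F^l)\geq\dist(E^{k_0},F^l)-r_1(k_0\tau)-\lambda_0-o(1)\geq r_2(l\tau)+3\lambda_0-o(1).
\]
So $S_{k_0}$ lies in $K=\{g_2\geq2\lambda_0\}$, which has positive distance from $G_2$. Apply Lemma \ref{sweep} to the sets $H_n\supset K$ that Proposition \ref{gamma}(ii) provides for $G_2^c$. By Proposition \ref{gamma}(i),
\[
P_0(G_2\setminus G_1)=P_0(G_2^c\cup G_1)\leq P_0(G_2)+a_1|G_1\cap G_2| .
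\]
In the same way $P_0(G_1\setminus G_2)\leq P_0(G_1)+a_2|G_1\cap G_2|$. The sum of these inequalities contradicts \eqref{equal}.
\end{proof}

\subsection{Identification of the limit}
\begin{crllr}\label{sandwich}
Let $A$ and $u$ be as in Theorem \ref{cmnp}, let $\lambda,t_0>0$, and let $E_-^k\subset E_+^k$ be bounded sets. Assume that $E_+^k$ and $(E_-^k)^c$ are superflows, $E_+^0\subset\{d_A\leq\lambda\}$ and $E_-^0\supset\{d_A\leq-\lambda\}$. Then for large $n$ and all $t\leq t_0$,
\[
\{u(\cdot,t)\leq-3\lambda\}\subset E_-^{\lfloor t/\tau\rfloor}\subset E_+^{\lfloor t/\tau\rfloor}\subset\{u(\cdot,t)\leq3\lambda\}.
\]
\end{crllr}

\begin{proof}
By Lemma \ref{speed}, the sets $E_\pm^k$ and $\bar E^k_{\pm2\lambda}$ are uniformly bounded for bounded times. By Theorem \ref{cmnp}(ii), so are the sets $\{u(\cdot,t)\leq0\}$. Proposition \ref{avoid} gives $E_+^k\subset\bar E^k_{2\lambda}$ and $\bar E^k_{-2\lambda}\subset E_-^k$. Now apply Theorem \ref{cmnp}(ii) again.
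\end{proof}

The next definition measures the failure of translation invariance.

\begin{dfntn}\label{defect}
We use lattice units. A number $h\geq0$ is a \emph{defect bound at $T$} if the following holds for all $1$-Lipschitz $f\geq\|\cdot\|-T^2$ and all $0\leq\rho\leq T$. Whenever $S$ is an $f$-minimizer and $S'$ is an $(f-\rho-h)$-minimizer, we have $S+B_\rho\subset S'$.
\end{dfntn}

\begin{thrm}\label{criterion}
Let $\tau_n\to0$ and $0<\e_n=o(\tau_n)$. If there are defect bounds $h_n$ at $T_n=\tau_n/\e_n^2$ with $\e_nh_n=o(\tau_n)$, then the scheme homogenizes along $(\e_n,\tau_n)$.
\end{thrm}

\begin{proof}
By Corollary \ref{sandwich} it suffices to show that $A^k$ and $(A^k)^c$ are superflows. By Lemma \ref{density}(a), for $k\tau\leq t_0$ the set $A^k$ lies in a ball of radius $O(\tau^{-1/2})$. In lattice units this radius is $o(T^2)$, and $1/\e\leq T$. So Definition \ref{defect} applies below.

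By \eqref{comp}, $S^-\subset A^{k+1}\subset S^+$, where $S^\pm$ is a $(d_{A^k}\mp2M\e)$-minimizer. Let $\delta=\e h+2M\e$ and $\delta<r\leq1$. If $S$ is a $(d_{A^k}-r)$-minimizer, then $S^++B_{r-\delta}\subset S$. If $S$ is a $(-d_{A^k}-r)$-minimizer, then $S^c$ is a $(d_{A^k}+r)$-minimizer, so $S^c+B_{r-\delta}\subset S^-$. These inclusions give \eqref{super} for $A^k$ and for $(A^k)^c$.
\end{proof}

\section{Dependence on the environment}\label{sec:env}
All proofs in this section use lattice units, with $T$ large.

\subsection{Periodic environments}
Here we combine lattice translations with density estimates, as in the theory of plane-like minimizers \cite{CL}.

\begin{thrm}\label{periodic}
In a $\Z^d$-periodic environment the scheme homogenizes along $(\e_n,\tau_n)$ if and only if $\e_n/\tau_n\to0$.
\end{thrm}

\begin{proof}
By Remark \ref{necessary} and Theorem \ref{criterion}, it suffices to show that a large constant $h$ is a defect bound. Let $S,S'$ be as in Definition \ref{defect}. For $y\in\Z^d$ the set $S+y$ is an $f(\cdot-y)$-minimizer. So $S+y\subset S'$ if $\|y\|<\rho+h$, by \eqref{comp}.

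Suppose $x\in S$, $x'\notin S'$ and $\|x-x'\|\leq\rho$. By Lemma \ref{density}(b) there are unit cubes with integer vertices in $S$ and in $(S')^c$, within distance $C$ of $x$ and $x'$. They differ by some $y\in\Z^d$ with $\|y\|\leq\rho+C$. This is impossible for $h>C$.
\end{proof}

\subsection{Environments with short-range dependence}
Let $s$ be a large integer, $r=s^d$, and $Q=z+[0,r)^d$ with $z\in\Z^d$. A site is \emph{free} if it lies in $Q$ at distance more than $R_0$ from $\partial Q$. For $X\subset\R^d$ and $\lambda\in\R$ let $m(X,\lambda,Q)$ be the minimum of
\[
\mathcal E(A,\lambda,Q)=\frac12\sum_{i\in Q}\sum_{j\sim i}c_{ij}|1_A(i)-1_A(j)|+\lambda|A\cap Q|
\]
over all $A\in\A_1$ with $1_A=1_X$ at the sites that are not free. Only the values of $1_X$ at sites within distance $R_0$ of $\partial Q$ matter.

Consider the cubes of the grid $z+s\Z^d$ that touch $\partial Q$, and call them \emph{pixels}. Let $N(X,Q)$ be the number of pixels whose closure meets $\partial X$.

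\begin{lmm}\label{transfer}
Assume short-range dependence and let $0<\kappa<1$. Almost surely, for all large $s$,
\[
|m(X,\lambda,Q)-m(X+y,\lambda,Q+y)|\leq r^\kappa\big(sr^{d-2}+s^{d-1}N(X,Q)\big)
\]
for all $X\subset\R^d$, all $|\lambda|\leq1$, and all $Q$ and $y\in\Z^d$ with $Q,Q+y\subset B_{r^7}$.
\end{lmm}

\begin{proof}
Let $\hat X$ be the union of the half-open pixels with center in $X$, and write $N=N(X,Q)$. Changing the datum at one site changes $m$ by at most $C$. So replacing $X$ by $\hat X$ changes $m$ by at most $Cs^{d-1}N$. Rounding $\lambda$ to $r^{-d}\Z$ changes it by at most $1$. The pixels form a connected family, and $\hat X$ separates at most $2dN$ adjacent pairs. Hence, for given $Q$ and $N$, there are at most $r^{C(1+N)}$ pairs $(\hat X,\lambda)$ to consider.

Fix one pair and let $Y=m(\hat X,\lambda,Q)$. Put $\varrho=r^{\kappa/(3d)}$. Let $\mathcal G$ be the event that in every unit cube meeting $B_{2r^7}$ the environment agrees with its approximation of range $\varrho$. Then $\PP(\mathcal G^c)$ is summable in $s$.

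Let $\w,\w'\in\mathcal G$ and let $A$ be optimal for $\w$. Compare $A$ with the set in which the free sites are all empty if $\lambda\geq0$, and all occupied otherwise. This shows that $A$ cuts at most $Cr^{d-1}$ bonds in $Q$. Define a competitor for $\w'$ by occupying the free sites of $\LL(\w')$ that lie in $A$. A unit cube of $Q$ contributes equally to the two energies, unless it is within distance $C$ both of $\partial Q\cup\partial A$ and of a place where the environments differ. In that case the contributions differ by at most $C$.

So \eqref{tal} applies with $b=C\varrho^d$ and $n=C\varrho^dr^{d-1}$. Take $t=\frac14r^\kappa(sr^{d-2}+s^{d-1}N)$. Since $s^d=r$, we have $t^2\geq cr^{2\kappa+d-1}(1+N)$, and therefore
\[
\PP\big(\mathcal G\cap\{|Y-\operatorname{Med}Y|\geq t\}\big)\leq8\exp\big(-cr^\kappa(1+N)\big).
\]
This is summable over $\hat X,\lambda,N,Q$ and $s$. The law of $Y$ does not change when $\hat X$ and $Q$ are both translated by $y$. The Borel--Cantelli lemma concludes the proof.
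\end{proof}

\begin{prpstn}\label{randomdefect}
Assume short-range dependence and let $\theta>\frac d{3d-1}$. Almost surely, for all large $T$ there is a defect bound $h\leq T^\theta$ at $T$.
\end{prpstn}

\begin{proof}
Let $s=\lceil T^{1/(3d-1)}\rceil$, $r=s^d$ and $h=r^{1+2\kappa}$, with $\kappa$ so small that $h\leq\min\{T^\theta,\sqrt T\}$. Note that $Ts\leq r^3$. Let $f,\rho,S,S'$ be as in Definition \ref{defect}. By Lemma \ref{density}(a), $S,S'\subset B_{2T^2}\subset B_{2r^6}$.

For $y\in\Z^d$ with $\|y\|\leq\rho+h/2$ put $X=S'-y$. In the environment translated by $-y$, the set $X$ is an $f'$-minimizer, where
\[
f'=f(\cdot+y)-\rho-h\leq f-h/2 .
\]
Fix $K\geq1$ such that $Q+B_{R_0}$ has diameter at most $Kr$ for cubes $Q$ of side $r$. Define
\[
U(y)=\{x:B_{Kr}(x)\subset S\setminus X\},\qquad V(y)=\{x:B_{4Kr}(x)\text{ meets both }S\text{ and }X^c\}.
\]

\textbf{Step 1} We show that $|U(y)|\leq Cr^{-\kappa}|V(y)|$.

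Tile $\R^d$ by a grid of cubes $Q$ of side $r$ with integer vertices. Its position will be chosen below. Let $T\lambda_Q$ be the value of $f-h/4$ at the center of $Q$, so that $f'\leq T\lambda_Q\leq f-h/8$ on $Q$. Put $\mathcal E=\sum_Q\mathcal E(\cdot,\lambda_Q,Q)$ and $\mathcal M=\sum_Qm(\cdot,\lambda_Q,Q)$. These are finite sums on bounded sets. We write $\mathcal E'$, $\mathcal M'$ and $m'$ for the same quantities in the translated environment.

Free sites of different cubes do not interact. Hence $\mathcal M(X)$ is the minimum of $\mathcal E$ among sets that agree with $X$ at all sites that are not free. Let $A$ attain it. By \eqref{submod} and the minimality of $S$,
\[
\mathcal M(X\cup S)-\mathcal M(X)\leq\mathcal E(A\cup S)-\mathcal E(A)\leq\mathcal E(S)-\mathcal E(S\cap A)\leq-\frac h{8T}|S\setminus A| .
\]
Similarly, if $A'$ attains $\mathcal M'(X\cup S)$, the minimality of $X$ gives
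\[
\mathcal M'(X)-\mathcal M'(X\cup S)\leq\mathcal E'(A'\cap X)-\mathcal E'(A')\leq\mathcal E'(X)-\mathcal E'(X\cup A')\leq0 .
\]
Adding the two inequalities, we find
\begin{equation}\label{cubes}
\frac h{8T}|S\setminus A|\leq\sum_Q\Big[(m-m')(X,\lambda_Q,Q)-(m-m')(X\cup S,\lambda_Q,Q)\Big].
\end{equation}

Call $Q$ \emph{active} if $Q+B_{R_0}$ meets $S\setminus X$. The other cubes contribute nothing to \eqref{cubes}. On $S\setminus X$ we have $f\leq C\sqrt T$ and $f'\geq-C\sqrt T$. So $|\lambda_Q|\leq CT^{-1/2}=o(1/r)$ for active $Q$. If $Q$ meets $U(y)$, then $Q$ is active, $Q\subset S$, and the boundary datum given by $X$ is empty. The isoperimetric inequality then forces $|A\cap Q|=0$. Thus $|S\setminus A|\geq|U(y)|$.

All active cubes and their pixels lie in $V_0=(S\setminus X)+B_{2Kr}$. Since $V_0+B_r\subset V(y)$, this set is covered by $Cr^{-d}|V(y)|$ balls of radius $r$. By Lemma \ref{density}(c), the points of $V_0$ within distance $Cs$ of $\partial S\cup\partial X$ have measure at most $C(s/r)|V(y)|$. By averaging, we can position the grid so that at most a fraction $Cs/r$ of this set lies within distance $Cs$ of the faces of the grid. Then
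\[
\sum_{Q\text{ active}}s^d\big(N(S,Q)+N(X,Q)\big)\leq C(s/r)^2|V(y)| .
\]
There are at most $r^{-d}|V(y)|$ active cubes, and $N(X\cup S,Q)\leq N(S,Q)+N(X,Q)$. So Lemma \ref{transfer} bounds the right side of \eqref{cubes} by $Cr^{\kappa-2}s|V(y)|$. As $Ts\leq r^3$, the claim follows.

\textbf{Step 2} We show that $|V(y)|\leq C|U(y')|$ for some $y'\in\Z^d$ with $\|y'-y\|\leq Cr$.

Let $x\in V(y)$. By Lemma \ref{density}(b) there are balls $B_{3Kr}(p_x)\subset S$ and $B_{3Kr}(q_x)\subset\R^d\setminus S'$ with $\|p_x-x\|\leq C_1r$ and $\|q_x-x-y\|\leq C_1r$. Choose at least $cr^{-d}|V(y)|$ points $x\in V(y)$ at mutual distance more than $2(C_1+K)r$. For a fixed fraction of them, the vectors $q_x-p_x$ are within distance $Kr$ of one and the same $y'\in\Z^d$. The corresponding balls $B_{Kr}(p_x)$ are disjoint and lie in $U(y')$.

\textbf{Step 3} Conclusion.

Suppose $S+B_\rho\not\subset S'$. Then $V(y)$ contains a ball of radius $r$ for some $y\in\Z^d$ with $\|y\|\leq\rho+C$. By Steps 1 and 2, we can move $y$ by at most $Cr$ and multiply $|V(y)|$ by at least $cr^\kappa$. Since $h/r\to\infty$, this can be repeated any fixed number of times. That contradicts $|V(y)|\leq Cr^{6d}$.
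\end{proof}

We can now prove the main result.

\begin{thrm}\label{main}
Let $d\geq2$ and let the environment have short-range dependence. Then with probability one the following holds. If $\alpha<\frac{d-1}{2d-1}$ and $\e_n,\tau_n\to0$ with $\tau_n\geq\e_n^\alpha$, then all discrete flows starting near any compact set converge to the flow \eqref{flow}, with the deterministic norm $\varphi$ of Proposition \ref{gamma}.
\end{thrm}

\begin{proof}
The condition on $\alpha$ reads $(2-\alpha)\frac{2d-1}{3d-1}>1$. Choose a rational $\theta>\frac d{3d-1}$ with $(2-\alpha)(1-\theta)>1$. Since $T\geq\e^{\alpha-2}$, we have $\e T^\theta/\tau=T^{\theta-1}/\e\to0$. Apply Proposition \ref{randomdefect} and Theorem \ref{criterion}.
\end{proof}

If the law of the environment is invariant under rotations, so is $\varphi$, by Proposition \ref{gamma} (see also \cite{ACR}). This gives the motion predicted in \cite{R}, in the present range of time steps.

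\begin{crllr}\label{mcf}
Consider the random parking lattice with $c_{ij}=1$ and the Euclidean distance. There is $\sigma>0$ such that almost surely, for $\e_n,\tau_n$ as in Theorem \ref{main}, the discrete flows converge to the level set mean curvature flow $V=-\sigma\kappa$.
\end{crllr}

\subsection{High dimensions}
For regular laws the admissible exponent tends to $1$ as $d\to\infty$. The assumption below covers, for instance, uniformly distributed weights.

\begin{thrm}\label{highd}
Let $d\geq4$, $\LL=\Z^d$ and $c_e=F(\w_e)$, where the $\w_e$ are independent standard Gaussians and $F:\R\to[1/M,M]$ is Lipschitz. Fix $\alpha<1-\frac2d$, a compact set $A$, and sequences with $\e_n\leq1/n$ and $\e_n^\alpha\leq\tau_n\to0$. Almost surely, all discrete flows starting near $A$ converge to the flow \eqref{flow}.
\end{thrm}

\begin{proof}
Constants may now depend on $F$. Let $r=\lceil T^{2/(d+2)+\kappa}\rceil$. For small $\kappa>0$ we have $r=o(\sqrt T)$ and $\e r=o(\tau)$.

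\textbf{Step 1} One step is almost deterministic.
Fix a deterministic $1$-Lipschitz $f\geq\|\cdot\|-T^2$, and let $S_t(\w)$ be the largest $(f-t)$-minimizer. For $z\in\Z^d$ let $Q_z$ be the union of the cells with site in $z+[0,r)^d$. Let $\bar f(z)$ be the smallest median of
\[
Y_z=\inf\{t:|S_t\cap Q_z|\geq r^d/2\}.
\]
By stationarity and \eqref{comp}, $\bar f$ is $1$-Lipschitz. Extend it to $\R^d$ with the same constant. By Lemma \ref{density}(a), $|\bar f-f|\leq C\sqrt T$.

Let $D=S_t(\w)\setminus S_{t+r}(\w')$. Testing the two sets with their intersection and union gives
\[
\frac rT|D|\leq\sum_{e\text{ with an end in }D}|F(\w_e)-F(\w_e')|\leq C|D|^{1/2}\|\w-\w'\|_{\ell^2}.
\]
So $|D|\geq r^d/2$ implies $\|\w-\w'\|_{\ell^2}\geq cT^\kappa$. Hence the event $\{Q_z\subset S_{\bar f(z)-2r}\}$ has distance at least $cT^\kappa$ from $\{Y_z\geq\bar f(z)\}$. Likewise $\{|Q_z\cap S_{\bar f(z)+2r}|=0\}$ has distance at least $cT^\kappa$ from $\{Y_z\leq\bar f(z)\}$. By Gaussian concentration, both have probability at most $\exp(-cT^{2\kappa})$.

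Exclude these events for all $z\in B_{3T^2}$. By Lemma \ref{density}(a) and (b), every $(f-t)$-minimizer $S$ with $|t|\leq T$ then satisfies
\begin{equation}\label{median}
\{\bar f\leq t-C_0r\}\subset S\subset\{\bar f\leq t+C_0r\}.
\end{equation}

\textbf{Step 2} Deterministic barriers.
For rational $\lambda>0$ define
\[
E_\pm^0=\e^{-1}\{d_A\leq\pm\lambda\},\qquad E_\pm^{k+1}=\big\{\overline{d_{E^k_\pm}}\leq\pm2C_0r\big\},
\]
where empty sets stay empty. These sets grow by at most $C\sqrt T$ in each step, so Step 1 applies to $f=d_{E^k_\pm}$ for $k\leq t_0/\tau$. Since $T\geq n$, almost surely \eqref{median} holds for all these $f$ when $n$ is large.

By \eqref{comp}, induction and \eqref{median} with $t=\pm2M$, we get $E_-^k\subset A^k\subset E_+^k$. Since $\bar f$ is $1$-Lipschitz, \eqref{median} also shows that $\e E_+^k$ and $(\e E_-^k)^c$ are superflows with $\delta=3C_0\e r$. Apply Corollary \ref{sandwich}.
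\end{proof}

\section{Pinning in the plane}\label{sec:pin}
Let $d=2$, let $\LL$ be any lattice, and let the weights be independent with densities bounded by $M$. Random lattices are covered by conditioning. We use lattice units.

The sides of the cells form a planar graph whose edges $e$ carry the weights $c_e$. Boundaries of bounded sets in $\A_1$ are exactly the finite subgraphs with even degrees, and $\partial(A\Delta A')=\partial A\,\Delta\,\partial A'$ as sets of edges. Let $\Theta(p)$ be the weight of a path $p$, and $\Theta(x,y)$ the least weight of a path between the vertices $x$ and $y$. Minimizing paths are called \emph{geodesics}. Almost surely they are unique, so two geodesics that meet do so in a single subpath. The geodesic from $x$ to $y$ has between $c\|x-y\|$ and $C(1+\|x-y\|)$ edges. Hence \eqref{tal} gives
\begin{equation}\label{fpp}
\PP\Big(|\Theta(x,y)-\EE\Theta(x,y)|\geq t\sqrt{1+\|x-y\|}\Big)\leq Ce^{-ct^2}.
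\end{equation}

\subsection{Disjoint geodesics separate}
Let $v$ be a large integer and $L=v^3$. Split a path $p$ with $nL$ edges into \emph{blocks} $p_1,\dots,p_n$ of $L$ edges, where $p_j$ runs from $y_{j-1}$ to $y_j$. Call $p_j$ \emph{shadowed} if some geodesic, with no edge in $p$, passes within distance $v$ of $y_{j-1}$, of $y_j$, and of at least half of the vertices of $p_j$.

The next lemma and its proof adapt the attractive geodesics proposition of \cite{DEP}. We need a version for general lattices, with no condition on slopes.

\begin{lmm}\label{attract}
Fix a ball of radius $v^7$. With probability at least $1-Ce^{-v^c}$, every geodesic in this ball with $nL$ edges, $n\geq v^2$, has at least $cnv^{-3/5}$ blocks that are not shadowed.
\end{lmm}

\begin{proof}
\textbf{Step 1} A decreasing event.
Let $p$ be a geodesic and $w_j=\Theta(p_j)$. Suppose $q$ shadows $p_j$, and let $q'$ be its subpath between vertices near $y_{j-1}$ and $y_j$. Suppose a vertex $x$ of $p_j$ is within distance $v$ of the part of $q$ beyond the end near $y_j$. Then
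\[
\Theta(y_{j-1},x)\geq w_j+\Theta(y_j,x)-Cv,\qquad\text{while}\qquad\Theta(y_{j-1},x)=w_j-\Theta(x,y_j).
\]
So there are at most $Cv$ such vertices, and the same holds at the other end. Hence $q'$ passes within distance $v$ of at least $L/3$ vertices of $p_j$. Among them are $cL/v$ vertices at mutual distance more than $4v$, and $q'$ has at least $cv$ edges within distance $2v$ of each.

Thus the following event $\mathcal B_j$ occurs. There is a self-avoiding path with at most $CL$ edges, none of them in $p$, such that
\begin{itemize}
\item its ends are within distance $2v$ of $y_{j-1}$ and $y_j$;
\item at least $c_1L$ of its edges lie in the tube $p_j+B_{2v}$;
\item its weight is at most $w_j+Cv$.
\end{itemize}
Given the weights on $p$, this event is decreasing in the other weights.

\textbf{Step 2} The probability of $\mathcal B_j$.
Put $\Theta_j=\Theta(y_{j-1},y_j)$ and $\mu_j=\EE\Theta_j$. By \eqref{fpp} and the triangle inequality, outside an event of probability $Ce^{-v^c}$ all geodesics under consideration satisfy
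\begin{equation}\label{typical}
\sum_jw_j\leq\sum_j\mu_j+Cv^{1/25}\sqrt{nL},\qquad w_j\geq\mu_j-Cv^{1/25}\sqrt L .
\end{equation}
Now fix a path $p$ that is a geodesic for some weights, and fix numbers $w_j$ satisfying \eqref{typical}. The events $\mathcal B_j$ then depend only on weights off $p$, and we compute with the unconditioned law. Let $\pi_j=\PP(\Theta_j>w_j-v)$. By \eqref{fpp} and \eqref{typical},
\[
\mu_j-w_j+v\leq\EE(\Theta_j-w_j+v)_+\leq Cv^{1/25}\sqrt L\,\pi_j+1 .
\]
Summing, and using $\sqrt{nL}\leq n\sqrt v$, we obtain $\frac1n\sum_j\pi_j\geq cv^{-27/50}$.

Write $c_e=F_e(g_e)$, with independent standard Gaussians $g_e$ and increasing $F_e$. The density bound gives $F_e(b)-F_e(a)\geq\PP(a<g_e<b)/M$. Fix a large constant $K$ and take a union bound over paths and subsets of their edges. With probability at least $1-e^{-L}$, no self-avoiding path of at most $CL$ edges starting in $B_{2v}(y_{j-1})$ has $c_1L/2$ edges with $|g_e|>K$.

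Add $K'v^{-2}$ to $g_e$ on the edges of the tube. On the event just described, this raises the weight of every path eligible for $\mathcal B_j$ by at least $cK'v$. If $\mathcal B_j$ holds for the raised weights and the constant $K'$ is large, the original weights therefore satisfy $\Theta_j\leq w_j-v$.

The tube has at most $CvL=Cv^4$ edges, so the shift has bounded $\ell^2$-norm. The density of the shifted Gaussian law is thus bounded in $L^{10}$, and H\"older's inequality gives
\[
\pi_j\leq C\,\PP(\mathcal B_j^c)^{9/10}+e^{-L}.
\]
By Jensen's inequality, $\frac1n\sum_j\PP(\mathcal B_j^c)\geq2c_2v^{-3/5}$ for some $c_2>0$.

\textbf{Step 3} Summing over paths.
The event $\mathcal B_j$ depends only on weights within distance $CL$ of $y_j$. So these events split into boundedly many families of independent events. By Hoeffding's inequality, the probability that fewer than $c_2nv^{-3/5}$ of them fail is at most $C\exp(-cv^{4/5})$.

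This event is decreasing in the weights off $p$, while the event that $p$ is a geodesic is increasing in them. Apply Harris' inequality conditionally on the weights on $p$. The probability that $p$ is a geodesic, satisfies \eqref{typical} and violates the lemma is then at most
\[
C\exp(-cv^{4/5})\,\PP(p\text{ is a geodesic}).
\]
Sum over $p$. The expected number of geodesics in the ball is at most the number of pairs of vertices, which is polynomial in $v$.
\end{proof}

\subsection{Interfaces move by large jumps}
\begin{lmm}\label{jump}
There is a constant $K_0$ with the following property. Let $\ell=v^6$ with $v$ large, and let $x\in\R^2$. With probability at least $1-C\ell^{-2}$, for all $T\geq\ell^{K_0}$ and all bounded minimizers $A,A'$ as in Lemma \ref{density}, possibly for different $f$, the set $D=A\Delta A'$ satisfies
\[
|D\cap B_\ell(x)|=0\qquad\text{or}\qquad|D\cap B_{5\ell}(x)|\geq\ell^{19/18}.
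\]
\end{lmm}

\begin{proof}
Take $x=0$. Fix $K\geq12$ such that geodesics between vertices of $B_{6\ell}$ stay in $B_{K\ell/2}$.

\textbf{Step 1} Minimizers are exact ground states.
For integers $\ell\leq\rho\leq2K\ell$ let $\Sigma_\rho=B_{\rho+R_0}\setminus B_\rho$. Call $\rho$ \emph{good for $A$} if at most $J$ edges of $\partial A$ meet $\Sigma_\rho$. By Lemma \ref{density}(c), $\partial A$ has at most $C\ell$ edges in $B_{3K\ell}$. So we can fix $J$ such that all but $\ell/10$ radii are good. For good $\rho$ there are at most $C\ell^J$ possible configurations of $A$ on the sites of $\Sigma_\rho$.

Fix such a configuration, and consider $P$ as a function of the states of the sites in $B_\rho$. We use the isolation argument of \cite{MVV}. Suppose the two best states differ in energy by at most $g=\ell^{-J-5}$. Some bond $e$ is cut by exactly one of them, and then $c_e$ lies within $g$ of a number determined by the other weights. This has probability at most $C\ell^2g$. With probability at least $1-C\ell^{-2}$, it happens for no radius and no configuration, and the conclusion of Lemma \ref{attract} holds in $B_{v^7}$. We work on this event.

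By Lemma \ref{density}(a), $A$ minimizes $P$ under perturbations in $B_{3K\ell}$ up to an error $C\ell^2T^{-1/2}$. For $K_0=2J+16$ this error is less than $g$. So for good $\rho$, the set $A$ is the unique minimizer of $P$ in $B_\rho$ with its values on $\Sigma_\rho$. The same holds for $A'$. In particular both sets minimize $P$ in $B_{K\ell}$.

\textbf{Step 2} The case where $\partial D$ is short.
Suppose at most $c_0\ell$ edges of $\partial D$ meet $B_{3\ell}$, with $c_0$ small. Then some $\rho\in[\frac32\ell,\frac52\ell]$ is good for $A$ and $A'$, and $\Sigma_\rho$ misses $\partial D$. If $\Sigma_\rho$ lies outside $D$, uniqueness gives $|D\cap B_\ell|=0$. Otherwise $\Sigma_\rho\subset D$, and the isoperimetric inequality gives $|B_\rho\setminus D|\leq Cc_0^2\ell^2$. Then $|D\cap B_{5\ell}|\geq c\ell^2$.

\textbf{Step 3} The case where $\partial D$ is long.
By symmetry we may assume that at least $c_0\ell/2$ edges of $\partial A\setminus\partial A'$ meet $B_{3\ell}$. Decompose each of $\partial A$ and $\partial A'$ into edge-disjoint cycles. By minimality none of them lies in $B_{6\ell}$.

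A \emph{strand} of $A$ is a maximal subpath in $B_{4\ell}$ of one of its cycles that meets $B_{3\ell}$. Strands of $A'$ are defined with $B_{6\ell}$ and $B_{5\ell}$. Each strand has at least $c\ell$ edges, so there are at most $C$ of them. Each is a geodesic, since replacing it modulo $2$ by a lighter path would decrease $P$.

Remove the edges of the strands of $A'$ from the strands of $A$. At most $C$ subpaths remain. One of them, $p$, has at least $c\ell$ edges, and none of these belongs to $\partial A'$.

Call a vertex $y$ of $p$ \emph{exposed} if $\dist(y,\partial A')>v$. In $B_v(y)$ the set $D$ then coincides with $A$ or with $A^c$, so $|D\cap B_v(y)|\geq cv^2$ by Lemma \ref{density}(b). Suppose that $|D\cap B_{5\ell}|<\ell^{19/18}=\ell v^{1/3}$. Each point is within distance $v$ of at most $Cv$ vertices of $p$. Hence at most $C\ell v^{-2/3}$ vertices are exposed.

By averaging over $L$ starting points, we can shorten $p$ to $n\geq cv^3$ blocks so that at most $Cnv^{-2/3}$ blocks have an exposed endpoint. Also at most $Cnv^{-2/3}$ blocks have half of their vertices exposed. Every other block is shadowed, unless it comes within distance $v$ of two different strands of $A'$.

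Suppose the same two strands come within distance $v$ of both $p_j$ and $p_{j'}$. Remove their subpaths between these two places, and add modulo $2$ two connecting geodesics of weight at most $CL$. Minimality of $A'$ gives $|j-j'|\leq C$. So at most $C$ blocks are close to two strands.

Altogether at most $Cnv^{-2/3}+C$ blocks are not shadowed. Since $\frac23>\frac35$, this contradicts Lemma \ref{attract}.
\end{proof}

\begin{thrm}\label{pinning}
Let $d=2$ and let the weights be independent with densities bounded by $M$. There is $\beta>0$, depending only on $M$ and the norm, such that with probability one the following holds. If $\e_n\to0$, $\tau_n\leq\e_n^{1-\beta}$ and $\sup_nP_{\e_n}(A_n(0))<\infty$, then the discrete flows satisfy
\[
\lim_{n\to\infty}\ \sup_{t\geq0}\big|\big(A_n(t)\Delta A_n(0)\big)\cap B_R\big|=0\qquad\text{for every }R>0 .
\]
\end{thrm}

\begin{proof}
Let $\gamma=1/(2K_0)$ and $\beta=\gamma/20$. For $N$ a power of $2$ put $v=\lfloor N^{\gamma/6}\rfloor$ and $\ell=v^6$. Cover the plane by balls $B_\ell(x)$ such that the balls $B_{5\ell}(x)$ have bounded overlap. Call $B_\ell(x)$ \emph{bad} if the conclusion of Lemma \ref{jump} fails at $x$. By Markov's inequality and the Borel--Cantelli lemma, almost surely, for every $R$, the bad balls cover an area $o(N^2)$ of $B_{RN}$.

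Given $\e$, choose $N$ with $N/2<1/\e\leq N$, and put $D_k=A^{k+1}\Delta A^k$ in lattice units. Constants may now depend on the bound for the initial energies. Since $T\leq N^{1+\beta}$, estimate \eqref{diss} reads
\begin{equation}\label{budget}
\sum_{k\geq0}\int_{D_k}\dist(y,\partial A^k)\,dy\leq CTN\leq CN^{2+\beta}.
\end{equation}
It suffices to show that $|B_{RN}\cap\bigcup_kD_k|=o(N^2)$. If $T\leq\sqrt N$, then $\sum_k|D_k|\leq CTN$ as in Remark \ref{necessary}. So let $T\geq\sqrt N\geq\ell^{K_0}$.

The set $\partial A^0$ has at most $CN$ edges. Splitting $D_0$ at distance $N^{1/3}$ from it and using \eqref{budget} gives $|D_0|\leq CN^{5/3+\beta}$.

For $k\geq1$, Lemma \ref{jump} applies to $A^k$ and $A^{k+1}$. Suppose $B_\ell(x)$ is not bad and $|D_k\cap B_\ell(x)|>0$. Then $|D_k\cap B_{5\ell}(x)|\geq\ell^{19/18}$. By Lemma \ref{density}(c), at least half of this area is at distance more than $c\ell^{1/18}$ from $\partial A^k$. Hence
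\[
|D_k\cap B_\ell(x)|\leq C\ell^{-1/18}\int_{D_k\cap B_{5\ell}(x)}\dist(y,\partial A^k)\,dy .
\]
By \eqref{budget}, the sum over all $k\geq1$ and all balls that are not bad is at most $CN^{2+\beta-\gamma/18}=o(N^2)$.
\end{proof}

\subsection{An outlook on the critical time step}
For i.i.d.\ weights with a bounded density on $\Z^2$, Theorems \ref{main} and \ref{pinning} place the transition between $\tau=\e^{1-\beta}$ and $\tau=\e^{1/3-o(1)}$. The following prediction is only heuristic. One step of the scheme acts on lengths of order $\sqrt T$, and geodesics of this length are expected to wander by $T^{1/3}$. A defect bound of this order in Theorem \ref{criterion} would give homogenization for $\tau\gg\sqrt\e$, and we expect $\frac12$ to be the critical exponent.

\end{document}
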